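\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\rr}{\mathrm r}
\newcommand{\rt}{\mathrm t}
\newcommand{\rn}{\mathrm n}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}

\begin{document}
\title{Small Cap Decoupling for the Light Cone in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove sharp small cap decoupling for the light cone in $\R^4$, for all
exponents $p\ge2$ and all caps of diameter at most $R^{-1/2}$. The constant is
given by the three-term formula that Maldague and Guth obtained in $\R^3$. In
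$\R^{n+1}$ the formula holds for such caps if their number is at most
$R^{(n+1)/2}$, or if $p\ge2(n+3)/(n+1)$. For $n\ge4$ neither threshold can be
improved, because planks along a one-sheeted hyperboloid give a fourth
obstruction. The proof combines refined decoupling with an orthogonality
relation governed by the Lorentz form.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
For $n\ge2$, consider the truncated cone
$\{(\xi',|\xi'|):1\le|\xi'|\le2\}\subset\R^{n+1}$. Given a large number $R$ and
exponents $a,b\in[1/2,1]$, we cover its vertical $R^{-1}$-neighborhood by the
\emph{small caps}
\[
 \gamma=\Bigl\{\xi:\ \bigl||\xi'|-\lambda\bigr|\le R^{-a},\quad
 \Bigl|\frac{\xi'}{|\xi'|}-\omega\Bigr|\le R^{-b},\quad
 \bigl|\xi_{n+1}-|\xi'|\bigr|\le R^{-1}\Bigr\}.
\]
Here $\lambda\in[1,2]\cap(1+R^{-a}\Z)$, and $\omega$ runs through a maximal
$R^{-b}$-separated subset of $\mathbb S^{n-1}$. The caps have diameter
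$O(R^{-1/2})$, they are square when $a=b$, and their number is comparable to
\[
 N=R^{a+(n-1)b}.
\]
Let $D_p=D_p(R;a,b)$ be the least constant such that
\begin{equation}\label{eq:def}
 \Bigl\|\sum_\gamma f_\gamma\Bigr\|_p^p\le D_p\sum_\gamma\|f_\gamma\|_p^p
\end{equation}
whenever each $f_\gamma\in L^p(\R^{n+1})$ has spectrum (Fourier support) in
$\gamma$. The small cap problem is to find the order of growth of $D_p$.
Square root cancellation, focusing at a point, and concentration on one plank
show that $D_p$ is at least a constant times
\begin{equation}\label{eq:three}
 M_p=N^{\frac p2-1}+N^{p-2}R^{-1}+\bigl(NR^{-\frac{n-1}2}\bigr)^{p-2}.
\end{equation}

Decoupling into the canonical planks, of radial length $1$ and angular width
$R^{-1/2}$, is due to Bourgain--Demeter \cite{BD}. It does not give the right
bound for $D_p$, and Lorentz rescaling does not preserve the shape of small
caps. For $n=2$, the case $a=b=1/2$ was conjectured by Bourgain--Demeter--Kemp
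\cite{BDK}. Demeter--Guth--Wang \cite{DGW} deduced it from the square function
estimate of Guth--Wang--Zhang \cite{GWZ}. Maldague--Guth \cite{MG} then proved
$D_p\lesssim_\varepsilon R^\varepsilon M_p$ for $n=2$, for all $p$ and all cap
sizes, by means of an amplitude dependent wave envelope estimate. In higher
dimensions, Guth--Maldague--Oh \cite{GMO} treated a range of small caps on the
paraboloid, and Jeong--Oh \cite{JO} studied moment curves. To our knowledge,
the problem for the light cone has remained open for every $n\ge3$.

Proofs of local smoothing \cite{OAI} and of the cone square function estimate
\cite{T1,T2} have recently been announced in all dimensions. They concern the
exponent $2n/(n-1)$. For $n=3$ and $N\ge R^2$, they can be combined with
Lemma~\ref{lem:highlow} below to give another proof of our $L^3$ estimate, along
the lines of \cite{DGW}. When $N<R^{n-1}$, however, the critical exponent in
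\eqref{eq:three} is larger than $2n/(n-1)$. We do not use these results. The
only deep theorem that we need is that of \cite{BD}.

\subsection{The main estimates}
\begin{theorem}\label{thm:main}
Let $n\ge3$, $a,b\in[1/2,1]$, and $2\le p<\infty$. For every $\varepsilon>0$,
the estimate
\begin{equation}\label{eq:main}
 M_p\lesssim D_p\lesssim_\varepsilon R^\varepsilon M_p
\end{equation}
holds in each of the following cases:

\textup{(i)} $n=3$;

\textup{(ii)} $N\le R^{(n+1)/2}$;

\textup{(iii)} $p\ge2(n+3)/(n+1)$.

\noindent The constants do not depend on $R$, $a$, or $b$. The upper bound
remains true if the caps are dilated by a fixed factor.
\end{theorem}

Part (i) settles the problem in $\R^4$ for all the caps defined above. The same
formula is false in every higher dimension.

\begin{theorem}\label{thm:quadric}
Let $n\ge3$, $a,b\in[1/2,1]$, and $2\le p<\infty$. Then
\begin{equation}\label{eq:fourth}
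 D_p\gtrsim\bigl(N^2R^{-\frac32-(n-2)b}\bigr)^{\frac p2-1}.
\end{equation}
Consequently, the upper bound in \eqref{eq:main} fails by a power of $R$ when
\begin{equation}\label{eq:fail}
 a+b>\frac32,\qquad b<1-\frac1{2(n-2)},\qquad 2<p<2+\frac4{3+2(n-2)b}.
\end{equation}
\end{theorem}

Let $n\ge4$ and $a=1$, and let $b$ decrease to $1/2$. Then $\log_RN$ decreases
to $(n+1)/2$, and the upper limit for $p$ in \eqref{eq:fail} increases to
$2(n+3)/(n+1)$. Hence \emph{for $n\ge4$ both thresholds in
Theorem~\ref{thm:main} are optimal}. For $n\ge5$ the formula fails even for some
square caps. We do not determine $D_p$ outside cases (i)--(iii). Nor do we treat
radially longer caps, with $a<1/2$; the case $a=0$, $b=1$ contains the local
restriction estimate for the sphere in $\R^n$.

The upper bound is proved by studying the square function
$S=\sum_\theta|f_\theta|^2$ over the canonical planks. Refined decoupling
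controls $f$ where $S$ is close to its mean. The main task is to show that
little of the $L^2$ mass of $f$ lies where $S$ is much larger. On the paraboloid
one can use orthogonality on $R^{1/2}$-balls for this, since $S$ is essentially
constant on them. On the cone, $S$ varies at unit scale. We use instead that
the Lorentz form is $O(R^{-1})$ on the spectrum of $S$, which forces
$\int|f|^2S\sim\int S^2$. We prove a version of this relation localized to a
union of $R^{1/2}$-balls. In the remaining region we apply refined decoupling a
second time, to the Littlewood--Paley pieces of $S$.

Several ingredients come from earlier work. Refined decoupling is due to
Guth--Iosevich--Ou--Wang \cite{GIOW} and, independently, to Du and Zhang; see
Harris \cite{H} for the cone. We prove the weighted form that we need. The
high--low estimate of Lemma~\ref{lem:highlow} follows Guth--Solomon--Wang
\cite{GSW} and \cite{GMO}. The spectrum of $S$ was analyzed in \cite{GWZ}, and
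cone decoupling was applied to the high frequencies of a square function by
Guth--Maldague \cite{GM}. Ruled quadrics are a known obstruction in Kakeya-type
problems; see \cite{GZ}.

\subsection{Consequences}
The case $a=b=1/2$ of part (ii) extends the inequality of \cite{BDK,DGW} to all
dimensions.

\begin{corollary}[Square caps of side $R^{-1/2}$]\label{cor:square}
Let $n\ge3$, $a=b=1/2$, and $2\le p\le2(n+2)/n$. Then
\[
 \Bigl\|\sum_\gamma f_\gamma\Bigr\|_p\lesssim_\varepsilon
 R^{\frac n2(\frac12-\frac1p)+\varepsilon}
 \Bigl(\sum_\gamma\|f_\gamma\|_p^p\Bigr)^{1/p}.
\]
Both the power of $R$ and the range of $p$ are sharp.
\end{corollary}

Part (i) gives sharp long-time estimates for waves on the three-dimensional
torus. Write $e(t)=e^{2\pi it}$.

\begin{corollary}[Waves on $\mathbb T^3$]\label{cor:torus}
Let $1\le T\le K$ and $2\le p<\infty$. For all coefficients $c_k$ indexed by
$k\in\Z^3$ with $K\le|k|\le2K$,
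\begin{multline*}
 \frac1T\int_0^T\!\!\int_{[0,1]^3}\Bigl|\sum_kc_ke(k\cdot x+t|k|)\Bigr|^pdx\,dt\\
 \lesssim_\varepsilon K^\varepsilon
 \Bigl(K^{\frac{3p}2-3}+\frac{K^{3p-7}}T+\Bigl(\frac{K^2}T\Bigr)^{p-2}\Bigr)
 \sum_k|c_k|^p.
\end{multline*}
Each of the three terms is necessary.
\end{corollary}

For instance, if $|c_k|\le1$ and $T\ge K^{1/2}$, then the normalized $L^3$ norm
is $O(K^{3/2+\varepsilon})$, which is square root cancellation.

\subsection{Organization}
Section~\ref{sec:prelim} contains refined decoupling and the orthogonality
relation. Section~\ref{sec:reduction} reduces the upper bound to
Proposition~\ref{prop:main} and sets up its proof. Section~\ref{sec:mass} gives
three bounds for the mass of $f$ on level sets of the square function, and
Section~\ref{sec:opt} combines them. The lower bounds and
Corollary~\ref{cor:torus} are proved in Section~\ref{sec:examples}.

\subsection{Conventions}
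From now on $n\ge3$ and $R$ is large, and
\[
 \rho=R^{1/2},\qquad q=\frac{2(n+1)}{n-1},\qquad D=n+1.
\]
Constants implied by $\lesssim$ and $\sim$ may depend on $n$, on $p$, and on
fixed dilation factors. The notation $X\lessapprox Y$ means that
$X\le C_\varepsilon R^\varepsilon Y$ for each $\varepsilon>0$. We fix a real
radial Schwartz function $\varphi$ with $\widehat\varphi=1$ on $B(0,1)$ and
$\widehat\varphi=0$ outside $B(0,2)$, and put
$\varphi_L(x)=L^{-n-1}\varphi(x/L)$.

\section{Preliminaries}\label{sec:prelim}
\subsection{Null frames and planks}
For $\omega\in\mathbb S^{n-1}$, the radial, tangential, and normal components of
$z=(z',z_{n+1})$ in the frame of $\omega$ are
\[
 z_\rr=\frac{z_{n+1}+z'\cdot\omega}{\sqrt2},\qquad
 z_\rt=z'-(z'\cdot\omega)\omega,\qquad
 z_\rn=\frac{z_{n+1}-z'\cdot\omega}{\sqrt2}.
\]
We use them for both physical and frequency variables. The Lorentz form is
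\[
 Q(z)=z_{n+1}^2-|z'|^2=2z_\rr z_\rn-|z_\rt|^2.
\]
The box $\{|z_\rr|\le A,\ |z_\rt|\le B,\ |z_\rn|\le C\}$ is said to have
\emph{sides} $(A,B,C)$. For $0<\sigma\le1$, let $\Pi_\omega(\sigma)$ be the box
with sides $(1,\sigma,\sigma^2)$, and set
\[
 |x|_{\omega,\sigma}=|x_\rr|+\sigma|x_\rt|+\sigma^2|x_\rn|,\qquad
 P_\omega(\sigma)=\{\xi\in C_0\Pi_\omega(\sigma):\xi_\rr\ge C_0^{-1}\}.
\]
Here $C_0$ is any fixed constant. If $|\omega-\tilde\omega|\lesssim\sigma$, then
$\Pi_\omega(\sigma)$ and $\Pi_{\tilde\omega}(\sigma)$ are comparable, and
$|x|_{\omega,\sigma}\sim|x|_{\tilde\omega,\sigma}$.

\subsection{Refined decoupling}
For $\sigma=1$, the next statement is the cone decoupling theorem of \cite{BD}.
The general case follows by Lorentz rescaling.

\begin{theorem}[Bourgain--Demeter]\label{thm:BD}
Let $0<\sigma\le1\le K$. Suppose that the directions $\omega_i$ are
$\sigma/K$-separated and lie in a set of diameter $O(\sigma)$, and that $g_i$ has
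spectrum in $P_{\omega_i}(\sigma/K)$. Then
\[
 \Bigl\|\sum_ig_i\Bigr\|_q\lesssim_\varepsilon
 K^\varepsilon\Bigl(\sum_i\|g_i\|_q^2\Bigr)^{1/2}.
\]
\end{theorem}

Put $W_{\omega,\delta}(x)=\delta^{n+1}(1+|x|_{\omega,\delta})^{-3D}$. This weight
has integral $\sim1$.

\begin{lemma}\label{lem:refined}
Let $0<\delta\le1$, let $\omega$ range over a $\delta$-separated set, and let
$g_\omega\in L^2$ have spectrum in $P_\omega(\delta)$. If
$\sum_\omega|g_\omega|^2*W_{\omega,\delta}\le M$ on a set $Z$, then
\[
 \int_Z\Bigl|\sum_\omega g_\omega\Bigr|^q\lesssim_\varepsilon
 \delta^{-\varepsilon}M^{\frac2{n-1}}\sum_\omega\|g_\omega\|_2^2.
\]
\end{lemma}
\begin{proof}
Fix a large integer $J$ and put $K=\delta^{-1/J}$. Since $g_\omega$ has spectrum
in $C_0\Pi_\omega(\delta)$, we have
$|g_\omega|^2\lesssim|g_\omega|^2*W_{\omega,\delta}$. This proves the lemma for
bounded $K$, so assume that $K$ is large. Discard the functions that vanish
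identically, and define
\[
 h_\omega=|g_\omega|^2*\bigl[\delta^{n+1}(1+K^{-2}|\cdot|_{\omega,\delta})^{-3D}\bigr].
\]
Then $|g_\omega|^2\lesssim h_\omega$ and $\sum_\omega h_\omega\le K^{6D}M$ on $Z$.
Moreover,
\begin{equation}\label{eq:slow}
 h_\omega(x+y)\le(1+K^{-2}|y|_{\omega,\delta})^{3D}h_\omega(x).
\end{equation}

Arrange the directions in a tree with one root and levels $0,\ldots,J$. The
nodes at level $j\ge1$ are $K^{-j}$-separated directions, each within
$O(K^{1-j})$ of its parent, and the leaves are the given directions. For a node
$\tau$, let $g_\tau$ and $h_\tau$ be the sums of $g_\omega$ and $h_\omega$ over
the leaves below $\tau$. Put $I_\tau=\int|g_\tau|^qh_\tau^{1-q/2}$.

Let $\tau$ be a node at level $j<J$ with children $\tau_i$, and let
$\sigma=K^{-j}$. Tile space by translates $B$ of a box comparable to
$\{|x|_{\tau,\sigma}\le K^2\}$, with centers $x_B$. Choose Schwartz functions
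$\psi_B$ adapted to $B$, with $|\psi_B|\ge1$ on $B$ and with spectrum in
$K^{-2}\Pi_\tau(\sigma)$. Then $g_{\tau_i}\psi_B$ has spectrum in
$P_{\tau_i}(\sigma/K)$, for a larger fixed value of $C_0$.
Theorem~\ref{thm:BD} and H\"older's inequality give
\[
 \int_B|g_\tau|^q\lesssim
 K^\varepsilon\Bigl(\sum_i\|g_{\tau_i}\psi_B\|_q^2\Bigr)^{q/2}
 \le K^\varepsilon h_\tau(x_B)^{\frac q2-1}
 \sum_i\|g_{\tau_i}\psi_B\|_q^q\,h_{\tau_i}(x_B)^{1-\frac q2}.
\]
For leaves $\omega$ below $\tau$ we have
$|y|_{\omega,\delta}\lesssim|y|_{\tau,\sigma}$. By \eqref{eq:slow}, it follows
that $h_\tau\sim h_\tau(x_B)$ on $B$, and that $h_{\tau_i}(x)/h_{\tau_i}(x_B)$
grows at most polynomially away from $B$. The decay of $\psi_B$ absorbs this
growth. Summing over $B$ gives $I_\tau\lesssim K^\varepsilon\sum_iI_{\tau_i}$.

At the leaves, $I_\omega\lesssim\|g_\omega\|_2^2$. Thus the root satisfies
$I_\tau\lesssim_J\delta^{-\varepsilon}\sum_\omega\|g_\omega\|_2^2$. Since
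$q/2-1=2/(n-1)$ and $K^{6D}=\delta^{-6D/J}$, the lemma follows by taking $J$
large.
\end{proof}

\subsection{Orthogonality and the Lorentz form}
Let $\theta$ index a $\rho^{-1}$-separated set of directions $\omega_\theta$, and
let $f_\theta\in L^2$ have spectrum in $P_{\omega_\theta}(\rho^{-1})$. For a set
$\cA$ of indices, write
\[
 f_\cA=\sum_{\theta\in\cA}f_\theta,\qquad
 S_\cA=\sum_{\theta\in\cA}|f_\theta|^2,\qquad
 E_\cA=\sum_{\theta\in\cA}\|f_\theta\|_2^2.
\]
We use the same subscript convention for other families, and omit $\cA$ when it
contains all indices. If $\xi_1,\xi_2$ lie in two of these planks and
$u_j=\xi_j'/|\xi_j'|$, then $\xi_{j,n+1}=|\xi_j'|+O(R^{-1})$, and hence
\begin{equation}\label{eq:lorentz}
 Q(\xi_1-\xi_2)=-|\xi_1'||\xi_2'||u_1-u_2|^2+O(R^{-1}).
\end{equation}

\begin{lemma}\label{lem:orth}
Given $C_1$, there is a constant $C_2$ with the following property. If the
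directions $\omega_\theta$ are $C_2\rho^{-1}$-separated, and $u\in L^2$ has
spectrum in $\{|Q|\le C_1/R\}$, then
\[
 \int|f_\cA|^2u=\int S_\cA u.
\]
\end{lemma}
\begin{proof}
If $\theta_1\ne\theta_2$, then $|Q|>C_1/R$ on the spectrum of
$f_{\theta_1}\overline{f_{\theta_2}}$, by \eqref{eq:lorentz}. Since $Q$ is even,
the cross terms vanish.
\end{proof}

We apply this to sums of functions with spectrum in boxes
$CL^{-1}\Pi_\omega(L/\rho)$, where $1\le L\le\rho$. On each such box
$|Q|\le3C^2/R$. In particular, $|f_\theta|^2$ has spectrum in one of these boxes,
with $L=1$ and $C=2C_0$.

\section{The reduction to a square function hypothesis}\label{sec:reduction}
\subsection{The main proposition}
Small caps enter the proof only through a bound for the averages of
$|f_\theta|^2$ over balls.

\begin{proposition}\label{prop:main}
Let $1/2\le s\le1$, $\Lambda=R^s$, and $N=R^{(n-1)/2}\Lambda$. Suppose that the
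functions $f_\theta$ are as above, and that
\begin{equation}\label{eq:hyp}
 \frac1{|B(x,L)|}\int_{B(x,L)}|f_\theta|^2\lesssim\Lambda+\frac{\Lambda^2}L
 \qquad(x\in\R^{n+1},\ L\ge1).
\end{equation}
Then, uniformly in $s$,
\[
 \int|f|^p\lessapprox N^{\frac p2-1}E,\qquad p=2+\frac4{n-1+2s}.
\]
\end{proposition}

\subsection{Deduction of the upper bound in Theorem~\ref{thm:main}}
Each cap $\gamma$, or any fixed dilate of it, lies in a translate of a box with
sides $O(R^{-a}),O(R^{-b}),O(R^{-1})$ in its own frame. Suppose first that
$f_\gamma\in L^2$ has spectrum in a fixed dilate of this box and that
$\|f_\gamma\|_\infty\le1$. Take a maximal $\rho^{-1}$-separated set of directions
$\omega_\theta$, assign each cap to a nearest one, and let $f_\theta$ be the sum
of the $f_\gamma$ assigned to $\theta$. There are $O(\Lambda)$ summands, where
\[
 \Lambda=NR^{-(n-1)/2}=R^s,\qquad s=a+(n-1)(b-\tfrac12)\ge\tfrac12.
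\]
By bounded overlap, $E\lesssim\sum_\gamma\|f_\gamma\|_2^2$.

To verify \eqref{eq:hyp}, majorize $\mathbf1_{B(x,L)}$ by a nonnegative Schwartz
function with spectrum in $B(0,L^{-1})$ and integral $O(L^{n+1})$, and expand the
square. Each cap interacts with at most a constant times
\[
 \Bigl(1+\frac{R^a}L\Bigr)\min\Bigl\{R^{b-\frac12},\,1+\frac{R^b}L\Bigr\}^{n-1}
\]
caps assigned to $\theta$. This is $O(\Lambda/L)$ if $L\le R^a$, and $O(1)$ if
$L\ge\max\{R^a,R^b\}$. If $R^a\le L\le R^b$, then $L\ge R^{1/2}$, and it is
\[
 \lesssim(R^b/L)^{n-1}\le R^{(n-2)(b-\frac12)}R^b/L\le\Lambda/L.
\]
Thus \eqref{eq:hyp} holds.

Put $p_c=2+4/(n-1+2\min\{s,1\})$. We claim that
\begin{equation}\label{eq:critical}
 \int|f|^{p_c}\lessapprox N^{p_c-2}R^{-1}\sum_\gamma\|f_\gamma\|_2^2.
\end{equation}
If $s\le1$, then $N^{p_c/2-1}=R$, and this is Proposition~\ref{prop:main}. If
$s>1$, the function $(R/\Lambda)f$ satisfies \eqref{eq:hyp} with $R$ in place of
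$\Lambda$. The case $s=1$ of the proposition then bounds the left-hand side by
$(\Lambda/R)^{p_c-2}RE$, up to $R^\varepsilon$. This equals $N^{p_c-2}R^{-1}E$,
because $p_c-2=4/(n+1)$.

Now choose kernels $k_\gamma$ with $\|k_\gamma\|_1\lesssim1$, such that
$\widehat k_\gamma$ equals one on the box of $\gamma$ and vanishes outside its
double. Consider the operator $(g_\gamma)\mapsto\sum_\gamma g_\gamma*k_\gamma$ on
the product of counting measure and Lebesgue measure. Its norm is $O(1)$ on
$L^2$ and $O(N)$ on $L^\infty$. By \eqref{eq:critical}, it maps $L^{p_c,1}$ to
$L^{p_c}$ with norm $\lessapprox(N^{p_c-2}/R)^{1/p_c}$. Real interpolation gives
strong bounds at $p_c\pm\delta$ for any small fixed $\delta>0$. The Riesz--Thorin
theorem gives all other exponents, with a loss $R^{O(\delta)}$. Therefore
\[
 D_p\lessapprox
 \begin{cases}
 \bigl(NR^{-1/(p_c-2)}\bigr)^{p-2},&2\le p\le p_c,\\[2pt]
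 N^{p-2}R^{-1},&p\ge p_c.
 \end{cases}
\]
If $s\le1$, the first line equals $N^{p/2-1}$, and (ii) follows. If $s>1$, then
$p_c=2(n+3)/(n+1)$, and the second line completes (iii). If $s>1$ and $n=3$, the
first line equals $(N/R)^{p-2}$, which completes (i).

\subsection{Thickened square functions}
From here to the end of Section~\ref{sec:opt}, we work under the hypotheses of
Proposition~\ref{prop:main}. After splitting the indices into $O(1)$ classes, we
may assume that Lemma~\ref{lem:orth} applies with $C_1=12C_0^2$.

For $1\le L\le\rho$, define in the frame of $\omega_\theta$
\[
 w_{\theta,L}(x)=\frac1{L\rho^{n-1}R}
 \Bigl(1+\frac{|x_\rr|}L\Bigr)^{-D}\Bigl(1+\frac{|x_\rt|}\rho\Bigr)^{-D}
 \Bigl(1+\frac{|x_\rn|}R\Bigr)^{-D}.
\]
We call this the \emph{product weight} with sides $(L,\rho,R)$. Put
\[
 H_\theta^L=|f_\theta|^2*w_{\theta,L},\qquad H^L=\sum_\theta H_\theta^L,\qquad
 H=H^1,\qquad \cM=\max_{L\text{ dyadic}}H^L.
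\]
The function $H_\theta^L$ is nonnegative, has spectrum in
$2C_0\Pi_{\omega_\theta}(\rho^{-1})$, has integral $O(\|f_\theta\|_2^2)$, and
satisfies \eqref{eq:hyp} in place of $|f_\theta|^2$. Since $w_{\theta,L}$ is
essentially constant on $L$-balls and $L\le\Lambda$, we also have
\begin{gather}
 H_\theta^L\lesssim\Lambda^2/L,\qquad \cM\lesssim N\Lambda,\qquad
 H^L\le(\rho/L)H^\rho,\label{eq:size}\\
 H_\theta^L(x+y)\lesssim
 \Bigl(1+\frac{|y_\rr|}L+\frac{|y_\rt|}\rho+\frac{|y_\rn|}R\Bigr)^{3D}H_\theta^L(x).
 \label{eq:harnack}
\end{gather}
On $\R^d$ with $d<D$, the weights $v_A(y)=A^{-d}(1+|y|/A)^{-D}$ satisfy
$v_A*v_B\lesssim v_{\max\{A,B\}}$. Hence, if a kernel $k$ is dominated by a
product weight with sides $(L,B,C)$, where $B\lesssim\rho$ and $C\lesssim R$, then
\begin{equation}\label{eq:compose}
 H_\theta^{L_1}*|k|\lesssim H_\theta^{\max\{L,L_1\}}.
\end{equation}
This applies in particular to Schwartz kernels at scale $L\le\rho$. Finally,
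$W_{\omega_\theta,1/\rho}\lesssim w_{\theta,1}$, so Lemma~\ref{lem:refined} gives
\begin{equation}\label{eq:RD}
 \int_{\{H\le M\}}|f|^q\lessapprox M^{\frac2{n-1}}E.
\end{equation}

\subsection{High and low frequencies}
Write $G^\lo=G*\varphi_\Lambda$ and $G^\hi=G-G^\lo$, and set
\[
 \Omega=R^{\frac{n-3}2}\Lambda^2=R^{s-1}N\le N.
\]

\begin{lemma}\label{lem:highlow}
Let $G=\sum_{\theta\in\cA}G_\theta$ be either $S_\cA$ or $H_\cA^{L_1}$. For
$1\lesssim L\lesssim\Lambda$,
\begin{equation}\label{eq:annulus}
 \int_{|\eta|\sim1/L}|\widehat G(\eta)|^2d\eta
 \lesssim\min\{L,\rho\}^{n-3}\Lambda^2E_\cA.
\end{equation}
Moreover, $|G^\lo|\lesssim\Lambda\#\cA$ and
$\|G^\hi\|_2^2\lesssim\int_{|\eta|\ge1/\Lambda}|\widehat G|^2\lessapprox\Omega E_\cA$.
\end{lemma}
\begin{proof}
We claim that a point $\eta$ with $|\eta|\sim1/L$ lies in
$O(L\min\{L,\rho\}^{n-3})$ of the boxes $2C_0\Pi_{\omega_\theta}(\rho^{-1})$. This
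is trivial if $L\gtrsim R$. Otherwise we may assume that $|\eta'|\sim1/L$. Put
$u=\eta'/|\eta'|$ and $\lambda=\min\{1,L/\rho\}$. If $\eta$ lies in the box of
$\theta$, then $\omega_\theta$ is within $O(\lambda)$ of $\pm u$, and
$\omega_\theta\cdot u$ lies in an interval of length $O(L/R)$ determined by
$\eta$. Both conditions persist in the $\rho^{-1}$-neighborhood of
$\omega_\theta$. The image of surface measure under $\omega\mapsto\omega\cdot u$
has density $c(1-t^2)^{(n-3)/2}$. Hence these conditions define a set of measure
$O(\lambda^{n-3}L/R)$, and multiplication by $\rho^{n-1}$ proves the claim.

For a small constant $c>0$, Plancherel's theorem and \eqref{eq:hyp} give
\[
 \int_{|\eta|\sim1/L}|\widehat{G_\theta}|^2
 \le\|G_\theta*\varphi_{cL}\|_\infty\|G_\theta*\varphi_{cL}\|_1
 \lesssim\frac{\Lambda^2}L\|f_\theta\|_2^2.
\]
The Cauchy--Schwarz inequality now proves \eqref{eq:annulus}. Summing over dyadic
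$L$ gives the bound for the high frequencies. The bound for $G^\lo$ is
\eqref{eq:hyp} at scale $\Lambda$.
\end{proof}

\begin{lemma}\label{lem:pair}
If $0\le u\lesssim H_\cA^{L_1}$, then
\[
 \int S_\cA u\lessapprox\Lambda\#\cA\int u+\Omega E_\cA.
\]
\end{lemma}
\begin{proof}
Put $G=H_\cA^{L_1}$. We have
$\|u\|_2^2\lesssim\int uG\lesssim\Lambda\#\cA\int u+\|u\|_2\|G^\hi\|_2$, and
therefore $\|u\|_2^2\lesssim\Lambda\#\cA\int u+\|G^\hi\|_2^2$. Likewise,
$\int S_\cA u\lesssim\Lambda\#\cA\int u+\|S_\cA^\hi\|_2^2+\|u\|_2^2$. Now apply
Lemma~\ref{lem:highlow}.
\end{proof}

For dyadic $L\ge2$, put $\Delta_LG=G*(\varphi_L-\varphi_{2L})$. Put
$\Delta_1G=G*(\varphi_c-\varphi_2)$, where $c>0$ is so small that
$G*\varphi_c=G$ for the functions in Lemma~\ref{lem:highlow}. Then $\Delta_LG$
has spectrum in $\{|\eta|\sim1/L\}$, and for dyadic $L_*\ge1$,
\begin{equation}\label{eq:LP}
 G=G*\varphi_{2L_*}+\sum_{L\le L_*}\Delta_LG.
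\end{equation}

\section{Three bounds for the mass on a level set}\label{sec:mass}
Fix a sufficiently large constant $\kappa_0$. We shall show that
\begin{equation}\label{eq:goal}
 \int_{\{H\ge\kappa N\}}|f|^2\lessapprox\kappa^{-1/s}E\qquad(\kappa\ge\kappa_0).
\end{equation}
The first lemma of this section suffices for moderate $\kappa$. For large
$\kappa$, we treat separately the set
\[
 X_0=\{H^\rho\ge\kappa_0N\},
\]
where the square function is already large at scale $\rho$, and its complement.

\subsection{Moderate values}
\begin{lemma}\label{lem:moderate}
For $\kappa\ge\kappa_0$,
\[
 \int_{\{H\ge\kappa N\}}|f|^2\lessapprox\kappa^{-1}R^{-\frac{2(1-s)}{n+1}}E.
\]
\end{lemma}
\begin{proof}
Since $|H^\lo|\lesssim N$, we have $H^\hi\ge\kappa N/2$ on the set in question.
Let $v=\max\{-H^\hi,0\}$. By Lemma~\ref{lem:orth},
\[
 \frac{\kappa N}2\int_{\{H\ge\kappa N\}}|f|^2
 \le\int|f|^2(H^\hi+v)=\int SH^\hi+\int|f|^2v.
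\]
The spectrum of $H^\hi$ lies in $\{|\eta|\ge1/\Lambda\}$. Thus Plancherel's
theorem and Lemma~\ref{lem:highlow} give $|\int SH^\hi|\lessapprox\Omega E$.

Where $v>0$, we have $0\le H<H^\lo\lesssim N$, and so $v\lesssim N$. Since
$(n+1)/2\ge2$, it follows that
\[
 \int v^{\frac{n+1}2}\lesssim N^{\frac{n-3}2}\|H^\hi\|_2^2
 \lessapprox N^{\frac{n-3}2}\Omega E.
\]
H\"older's inequality and \eqref{eq:RD} yield
\[
 \int|f|^2v\lessapprox\bigl(N^{\frac{n-3}2}\Omega E\bigr)^{\frac2{n+1}}
 \bigl(N^{\frac2{n-1}}E\bigr)^{\frac{n-1}{n+1}}
 =N(\Omega/N)^{\frac2{n+1}}E.
\]
This also bounds $\Omega E$, because $\Omega\le N$. Finally,
$\Omega/N=R^{s-1}$.
\end{proof}

\subsection{Localization to heavy balls}
\begin{lemma}\label{lem:heavy}
For $1\le L_1\le\rho$, we have $\int_{X_0}|f|^2H^{L_1}\lessapprox\Omega E$.
\end{lemma}
\begin{proof}
Let $Y$ be the $\rho$-neighborhood of $X_0$. By \eqref{eq:harnack},
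$H^\rho\gtrsim\kappa_0N$ on $Y$. As $\kappa_0$ is large, this gives
$N\lesssim H^\rho\lesssim(H^\rho)^\hi$ on $Y$, and Lemma~\ref{lem:highlow}
implies
\begin{equation}\label{eq:Y}
 \int_YH^\rho\lessapprox(\Omega/N)E.
\end{equation}
Choose a Schwartz function $\psi\ge0$ with $\psi\ge1$ on $B(0,1)$ and with
spectrum in $B(0,1)$. Put
\[
 \chi=\mathbf1_Y*\rho^{-n-1}\psi(\cdot/\rho),\qquad
 \tilde\chi=\mathbf1_Y*\rho^{-n-1}(1+|\cdot|/\rho)^{-3D}.
\]
Then $\mathbf1_{X_0}\lesssim\chi\lesssim\tilde\chi\lesssim1$, and $\tilde\chi$ is
essentially constant on $\rho$-balls. With $G=H^{L_1}$, it suffices to bound
$\int|f|^2G\chi$. We apply \eqref{eq:LP} with $L_*\sim c_1\rho$, where $c_1$ is a
small constant.

Fix $L\le L_*$. Put $\sigma=L/\rho$ and $G'=H^{\max\{L,L_1\}}$, so that
$|\Delta_LG_\theta|\lesssim G_\theta'$ by \eqref{eq:compose}. Partition the
indices into groups $\tau$, each with directions within $\sigma$ of some
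$\omega_\tau$. Collect the groups into families $\cT$ according to a partition
of the sphere into pieces of diameter $\sim\sigma^{1/2}$. Let $\cT^+$ be the set
of indices whose directions are within $C\sigma^{1/2}$ of those in $\cT$. The
sets $\cT^+$ have bounded overlap, and
\begin{equation}\label{eq:count}
 \Lambda\#\cT^+\lesssim\sigma^{\frac{n-1}2}N.
\end{equation}

\emph{Step 1: only nearby directions contribute.} We claim that, for a suitable
constant $C$,
\begin{equation}\label{eq:near}
 \int|f|^2(\Delta_LG_\cT)\chi=\int|f_{\cT^+}|^2(\Delta_LG_\cT)\chi.
\end{equation}
Let $\theta\in\cT$. A point $\eta$ in the spectrum of $(\Delta_LG_\theta)\chi$
satisfies $|\eta_\rr|\sim1/L$ and $|\eta_\rt|+|\eta_\rn|\lesssim1/\rho$ in the
frame of $\omega_\theta$. Hence
\[
 |Q(\eta)|\lesssim(L\rho)^{-1},\qquad |\eta_{n+1}|\sim L^{-1},\qquad
 |\eta'-\eta_{n+1}\omega_\theta|\lesssim\rho^{-1}.
\]
Suppose that $\pm\eta=\xi_1-\xi_2$, with $\xi_1,\xi_2$ and $u_1,u_2$ as in
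\eqref{eq:lorentz}. Then $|u_1-u_2|\lesssim(L\rho)^{-1/2}$, and so
$|\eta'-\eta_{n+1}u_j|\lesssim(L\rho)^{-1/2}$ for $j=1,2$. It follows that
$|u_j-\omega_\theta|\lesssim L(L\rho)^{-1/2}=\sigma^{1/2}$. This proves
\eqref{eq:near}.

\emph{Step 2: a majorant to which Lemma~\ref{lem:orth} applies.} Fix $\tau$. Tile
space by translates $U$ of a box comparable to
$\{|x|_{\omega_\tau,\sigma}\le L\}$, which has sides $(L,\rho,R/L)$. Let
$\Psi_U\ge\mathbf1_U$ be Schwartz functions adapted to $U$, with spectrum in
$L^{-1}\Pi_{\omega_\tau}(\sigma)$. Define
\[
 u_\tau=\sum_Uc_U\Psi_U,\qquad c_U=\sup_UG_\tau'\cdot\sup_U\chi.
\]
Then $G_\tau'\chi\le u_\tau$. By \eqref{eq:harnack}, the function $G'_\tau$ is
essentially constant on each $U$ and varies at most polynomially from box to box.
Hence $u_\tau\lesssim G_\tau'$.

Let $x_U\in\overline U$ be a point where $\chi$ attains its supremum on $U$. The
box centered at $x_U$ with sides $(L,\rho,\rho)$ lies in a fixed dilate of $U$
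and has volume $\sim\sigma|U|$. On this box $G_\tau'\tilde\chi\gtrsim c_U$.
Summing over $U$ and using \eqref{eq:compose}, we get
\[
 \int u_\tau\lesssim\sigma^{-1}\int G_\tau'\tilde\chi
 \lesssim\sigma^{-1}\int_YH_\tau^\rho.
\]

\emph{Step 3: summation.} Put $u_\cT=\sum_{\tau\subset\cT}u_\tau$. We apply in
turn \eqref{eq:near}, Lemma~\ref{lem:orth}, Lemma~\ref{lem:pair},
\eqref{eq:count}, and \eqref{eq:Y}:
\begin{align*}
 \Bigl|\int|f|^2(\Delta_LG)\chi\Bigr|
 &\lesssim\sum_\cT\int|f_{\cT^+}|^2u_\cT=\sum_\cT\int S_{\cT^+}u_\cT\\
 &\lessapprox\sigma^{\frac{n-1}2}N\sigma^{-1}\int_YH^\rho+\Omega E
 \lessapprox\Omega E.
\end{align*}
The last step uses $n\ge3$. The remaining term of \eqref{eq:LP} satisfies
$|G*\varphi_{2L_*}|\lesssim H^\rho$. It is handled by Steps 2 and 3 with
$L=\rho$, $\sigma=1$, and a single family $\cT=\cT^+$ containing all indices.
There are $O(\log R)$ terms in all.
\end{proof}

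\subsection{Decoupling the square function}
Put
\[
 \beta=\frac{n^2-2n-1}{n+1}>0.
\]

\begin{lemma}\label{lem:light}
Let $\kappa\ge R^{1/(n+1)}$ and $1\le L_1\le\rho$, and let
\[
 X=\{H^{L_1}\ge\kappa N,\ \cM\le2\kappa N\}\setminus X_0.
\]
Then $X$ is empty unless $\kappa\lesssim\rho$, and
\[
 \int_X|f|^2\lessapprox
 R^{-1}\Bigl(\frac{R^s}\kappa\Bigl(\frac\rho\kappa\Bigr)^\beta\Bigr)^{\frac2{n-1}}E.
\]
\end{lemma}
\begin{proof}
On $X$ we have $H^L\lesssim N\rho/L$ for all $L$, by \eqref{eq:size}. This proves
the first assertion. Put $G=H^{L_1}$, and choose a dyadic $L_*\sim C\rho/\kappa$
with $C$ large. Then $1\le L_*\ll\rho$. By \eqref{eq:compose},
$|G*\varphi_{2L_*}|\le\kappa N/2$ on $X$. In view of \eqref{eq:LP}, the set $X$
is covered by the $O(\log R)$ sets
\[
 X_L=\{x\in X:|\Delta_LG(x)|\gtrsim\kappa N/\log R\},\qquad L\le L_*.
\]

Fix $L$, and put $\sigma=L/\rho$ and $L'=\max\{L,L_1\}$. On the spectrum of
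$\Delta_LG_\theta$ we have $|\eta_\rr|\sim|\eta_{n+1}|\sim1/L$. Let $g_\theta$ be
the part of $\Delta_LG_\theta$ with $\eta_{n+1}>0$. It is the convolution of
$G_\theta$ with a Schwartz kernel at scale $L$, so
$|g_\theta|\lesssim H_\theta^{L'}$. Since $G$ is real,
$\Delta_LG=2\operatorname{Re}\sum_\theta g_\theta$.

Group the indices into sets $\tau$ whose directions lie within $\sigma$ of
$\sigma$-separated points $\omega_\tau$. Then $g_\tau$ has spectrum in
$L^{-1}P_{\omega_\tau}(\sigma)$, for a larger fixed value of $C_0$. Each group
has $O(L^{n-1})$ elements. By \eqref{eq:size} and \eqref{eq:annulus},
\[
 \|g_\tau\|_\infty\lesssim m:=L^{n-2}\Lambda^2,\qquad
 \sum_\tau\|g_\tau\|_2^2\lesssim L^{n-3}\Lambda^2E.
\]
For $\theta\in\tau$, the weight $W_\tau=L^{-n-1}W_{\omega_\tau,\sigma}(\cdot/L)$
is dominated by the product weight with sides $(L,\rho,R/L)$ in the frame of
$\omega_\theta$. Hence \eqref{eq:compose} gives
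\[
 \sum_\tau|g_\tau|^2*W_\tau\lesssim mH^{L'}\lesssim m\kappa N\qquad\text{on }X.
\]
After a dilation by $L$, Lemma~\ref{lem:refined} with $\delta=\sigma$ yields
\[
 (\kappa N)^q|X_L|\lessapprox(m\kappa N)^{\frac2{n-1}}L^{n-3}\Lambda^2E.
\]
Equivalently,
\[
 \kappa N|X_L|\lessapprox
 \Bigl(\frac{\Lambda^2L^\beta}{\kappa N}\Bigr)^{\frac{n+1}{n-1}}E.
\]
Since $H\le2\kappa N$ on $X$, H\"older's inequality and \eqref{eq:RD} give
\[
 \int_{X_L}|f|^2\lessapprox(\kappa N|X_L|)^{\frac2{n+1}}E^{\frac{n-1}{n+1}}
 \lessapprox\Bigl(\frac{\Lambda^2L^\beta}{\kappa N}\Bigr)^{\frac2{n-1}}E.
\]
To finish, use $\Lambda^2/N=R^{s-(n-1)/2}$ and $L\lesssim\rho/\kappa$.
\end{proof}

\section{Optimization}\label{sec:opt}
\subsection{Proof of \eqref{eq:goal}}
Put $x_0=2s/(n+1)$, so that $1/(n+1)\le x_0\le1/2$. If $\kappa\le R^{x_0}$, then
$\kappa^{(1-s)/s}\le R^{2(1-s)/(n+1)}$, and Lemma~\ref{lem:moderate} gives
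\eqref{eq:goal}.

Now let $\kappa>R^{x_0}$. The set $\{H\ge\kappa N\}$ is covered by
$O(\log^2R)$ sets of the form $\{H^{L_1}\ge\kappa'N,\ \cM\le2\kappa'N\}$, with
$\kappa\le\kappa'\lesssim\Lambda$. It suffices to bound the mass on each of them
by $\kappa'^{-1/s}E$, up to $R^\varepsilon$. We may thus write $\kappa$ for
$\kappa'$.

By Lemma~\ref{lem:heavy}, the part of such a set inside $X_0$ carries mass
\[
 \lessapprox\frac\Omega{\kappa N}E=\frac{R^{s-1}}\kappa E\lesssim\kappa^{-1/s}E,
\]
because $\kappa\lesssim R^s$. For the part outside $X_0$, write $\kappa=R^x$,
where $x_0\le x\le\frac12+O(1/\log R)$. By Lemma~\ref{lem:light}, its mass is
$\lessapprox R^{F(x)}\kappa^{-1/s}E$, where
\[
 F(x)=\frac xs-1+\frac2{n-1}\Bigl(s-x+\beta\Bigl(\frac12-x\Bigr)\Bigr).
\]
This function is affine, and its values at the endpoints are
\[
 F\Bigl(\frac12\Bigr)=(2s-1)\Bigl(\frac1{n-1}-\frac1{2s}\Bigr),\qquad
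 F(x_0)=\frac{2\bigl(s(1+4n-n^2)-(n+1)\bigr)}{(n-1)(n+1)^2}.
\]
The first is nonpositive because $1\le2s\le2\le n-1$. The second is nonpositive
because $1+4n-n^2\le4$ for $n\ge3$ and $s\le1$. This proves \eqref{eq:goal}.

\subsection{Proof of Proposition~\ref{prop:main}}
Let $t=(n-1)/(n-1+2s)$, so that $p=2(1-t)+qt$. By H\"older's inequality,
\eqref{eq:goal}, and \eqref{eq:RD}, for $\kappa\ge\kappa_0$ we have
\[
 \int_{\{\kappa N\le H<2\kappa N\}}|f|^p\lessapprox
 \bigl(\kappa^{-1/s}E\bigr)^{1-t}\bigl((\kappa N)^{\frac2{n-1}}E\bigr)^t
 =N^{\frac p2-1}E.
\]
The same bound holds on $\{H<\kappa_0N\}$, where we use $\|f\|_2^2\lesssim E$ in
place of \eqref{eq:goal}. Since $H\lesssim N\Lambda$, only $O(\log R)$ dyadic
values of $\kappa$ occur. This completes the proof of the proposition, and hence
of the upper bound in Theorem~\ref{thm:main}.\qed

\section{Necessary conditions}\label{sec:examples}
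Each cap $\gamma$ contains a translate of a box with sides
$(cR^{-a},cR^{-b},cR^{-1})$ in its own frame. Let $\widehat\phi_\gamma\ge0$ be a
smooth bump adapted to this box, normalized so that $\phi_\gamma(0)=1$. Then,
for every $A$,
\begin{equation}\label{eq:bump}
 |\phi_\gamma(x)|\lesssim_A
 \bigl(1+R^{-a}|x_\rr|+R^{-b}|x_\rt|+R^{-1}|x_\rn|\bigr)^{-A}.
\end{equation}
In particular, $\|\phi_\gamma\|_p^p\lesssim NR$ for $p\ge1$. Assign the caps to
directions $\omega_\theta$ as in Section~\ref{sec:reduction}. Let $n_\theta$ be
the number assigned to $\theta$, and let $\Phi_\theta$ be the sum of the
corresponding $\phi_\gamma$. Since $\widehat\Phi_\theta\ge0$,
\begin{equation}\label{eq:plank}
 \operatorname{Re}\Phi_\theta\gtrsim n_\theta\quad\text{on}\quad
 T_\theta=\{|x|_{\omega_\theta,1/\rho}\le c\},\qquad
 |T_\theta|\sim R^{\frac{n+1}2}.
\end{equation}

\subsection{The three standard examples}
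These are the examples of \cite{MG}. For the first term of \eqref{eq:three}, take
$f_\gamma(x)=\pm e(x\cdot\xi_\gamma)\psi(x/R)$. Here $\xi_\gamma$ is the center
of $\gamma$, and $\psi$ is a fixed Schwartz function with small spectrum and
$|\psi|\ge1$ on $B(0,1)$. For some choice of signs, the average of $|f|^2$ over
$B(0,R)$ is $\gtrsim N$. H\"older's inequality gives $D_p\gtrsim N^{p/2-1}$.

For the second term, take $f_\gamma=\phi_\gamma$. Then $|f|\gtrsim N$ on a ball
of radius $\sim1$, and so $D_p\gtrsim N^p/(N^2R)$. For the third, take
$f=\Phi_\theta$ for one $\theta$ with $n_\theta\sim\Lambda$. By \eqref{eq:plank},
$D_p\gtrsim\Lambda^pR^{(n+1)/2}/(\Lambda NR)=\Lambda^{p-2}$. This completes the
proof of Theorem~\ref{thm:main}.

\subsection{Planks along a hyperboloid}
We now prove Theorem~\ref{thm:quadric}. The hyperboloid $\{Q=-R^2\}$ contains an
$(n-2)$-parameter family of light rays in each null direction. We place planks
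along these rays. For each $\theta$, choose an $R^b$-separated set
\[
 Y_\theta\subset\{(y',0):y'\cdot\omega_\theta=0,\ |y'|=R\},\qquad
 \#Y_\theta\sim J:=R^{(n-2)(1-b)}.
\]
For a cap $\gamma$ assigned to $\theta$, define
\[
 f_\gamma=\sum_{y\in Y_\theta}\epsilon_{\theta,y}\,\phi_\gamma(\cdot-y),
\]
where the $\epsilon_{\theta,y}$ are independent random signs. The tangential
components of the points of $Y_\theta$ are $\gtrsim R^b$-separated also in the
frame of $\gamma$. By \eqref{eq:bump}, $\|f_\gamma\|_\infty\lesssim1$ and
$\|f_\gamma\|_1\lesssim JNR$. Hence
\[
 \sum_\gamma\|f_\gamma\|_p^p\lesssim JN^2R.
\]

If $x\in y+T_\theta$ with $y\in Y_\theta$, then in the frame of $\omega_\theta$ we
have $x_\rr x_\rn=O(R)$ and $|x_\rt|^2=R^2+O(R^{3/2})$. Thus all these planks lie
in the set
\[
 \Sigma=\{x:|x|\le3R,\ |Q(x)+R^2|\le CR^{3/2}\},\qquad
 |\Sigma|\lesssim R^{n+\frac12}.
\]
Averaging over the signs and using \eqref{eq:plank}, we find a choice for which
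\[
 \int_\Sigma|f|^2\ge\sum_\theta\sum_{y\in Y_\theta}\int_\Sigma|\Phi_\theta(x-y)|^2dx
 \gtrsim JR^{\frac{n+1}2}\sum_\theta n_\theta^2\gtrsim JN^2R.
\]
H\"older's inequality on $\Sigma$ gives
\[
 D_p\gtrsim\Bigl(\frac{JN^2R}{|\Sigma|}\Bigr)^{\frac p2-1}
 \gtrsim\bigl(N^2R^{-\frac32-(n-2)b}\bigr)^{\frac p2-1},
\]
which is \eqref{eq:fourth}. For $p>2$, this exceeds the first term of
\eqref{eq:three} by a power of $R$ when $a+b>3/2$. It exceeds the third when
$(n-2)(1-b)>1/2$, and the second when $(\frac32+(n-2)b)(\frac p2-1)<1$. These are
the conditions \eqref{eq:fail}.\qed

\subsection{Waves on the torus}
To prove Corollary~\ref{cor:torus}, we may assume that $K$ is large. Put $R=KT$,
and choose $a=b\in[1/2,1]$ with $R^a=K$. Assign each point $\xi_k=(k,|k|)/K$ to a
cap that contains it; each cap receives $O(1)$ points. Apply
Theorem~\ref{thm:main}(i), with dilated caps, to
\[
 f(z)=\psi(z/R)\sum_kc_ke(z\cdot\xi_k).
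\]
Here $\psi$ is a Schwartz function with bounded spectrum and $|\psi|\ge1$ on
$[0,1]^4$. We have $N=K^3$ and
$\sum_\gamma\|f_\gamma\|_p^p\lesssim R^4\sum_k|c_k|^p$. The substitution
$z=K(x,t)$ and periodicity in $x$ give the stated bound.

Random signs show that the first term is necessary, and the choice $c_k=1$ shows
the same for the second. For the third, let $c_k$ be the indicator function of
the points $k=(k_1,\bar k)$ with $K\le k_1\le3K/2$ and $|\bar k|\le(K/T)^{1/2}$.
There are $\sim K^2/T$ of them. The sum has size $\sim K^2/T$ when
$0\le t\le cT$, $|x_1+t|\le c/K$, and $|(x_2,x_3)|\le c(T/K)^{1/2}$, with $x$
taken modulo $\Z^3$. This set has relative measure $\sim T/K^2$, which gives the
third term.

\end{document}
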